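\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\ev}{\mathrm e}
\newcommand{\od}{\mathrm o}
\newcommand{\PP}{\mathbb P}

\title{Nonuniqueness of Finite-Energy Solutions to the\\ Einstein--Scalar Field Equations in $2+1$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gravity coupled to a massless scalar field in $2+1$ dimensions is not deterministic in the energy space. We exhibit a sequence of smooth solutions, arbitrarily close to Minkowski space, whose Cauchy data converge in the energy norm, while its even and odd terms converge strongly to two non-isometric spacetimes. The two limits have the same past and are smooth away from one null line. The same holds for the $3+1$ vacuum equations with polarized $U(1)$ symmetry. The mechanism is an infinite chain of gravitational deflections between thin beams of radiation.
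\end{abstract}

\tableofcontents

\section{Introduction}
The Einstein equations for a Lorentzian metric $g$ and a massless scalar field $\phi$ in $2+1$ dimensions are
\begin{equation}\label{eq:ES}
\Ric(g)=d\phi\otimes d\phi,\qquad \Box_g\phi=0.
\end{equation}
They hold exactly when the four-dimensional metric
\begin{equation}\label{eq:lift}
\widehat g=e^{-\sqrt2\phi}g+e^{\sqrt2\phi}dz^2,\qquad z\in\mathbb S^1,
\end{equation}
is Ricci-flat~\cite{Moncrief}. The energy $\int|\partial\phi|^2$ is scale invariant, so $H^1$ is both the energy space and the critical space. We show that small data in this space can have two different developments, even when only strong limits of smooth solutions are admitted.

\paragraph*{Rough solutions and the uniqueness problem.}
Smooth Cauchy data have a unique maximal development up to isometry, by Choquet-Bruhat and Geroch~\cite{CBG}. For the $3+1$ vacuum equations, the local theory reaches $H^s$ with $s>2$ by Klainerman--Rodnianski~\cite{KR} and Smith--Tataru~\cite{ST}. Klainerman, Rodnianski and Szeftel~\cite{KRS} controlled the time of existence by the $L^2$ norm of the curvature and the volume radius, and conjectured that well-posedness fails below $H^2$. Ettinger and Lindblad~\cite{EL} proved ill-posedness in $H^2$ in wave coordinates. Their result concerns regularity in one gauge and does not produce two spacetimes.

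The equations make sense in distributions for continuous metrics with square-integrable first derivatives~\cite{GT}. This is the class in Christodoulou's formulation of strong cosmic censorship~\cite{Chr}. A Cauchy theory at this regularity is available under additional structure. For spacetimes with two commuting Killing fields, see LeFloch--Smulevici~\cite{LS} and Le Floch--LeFloch~\cite{LL}. Luk and Rodnianski~\cite{LR1,LR2} treat metrics without symmetry that are regular along the spheres of a double null foliation. In their class, two sequences of vacuum solutions whose data have the same limit have the same limiting spacetime. To our knowledge, it has remained open whether this uniqueness of limits holds without angular regularity.

\paragraph*{The energy-critical reduction.}
With one spacelike Killing field, the vacuum equations become $2+1$ gravity coupled to a wave map, and \eqref{eq:ES} is the polarized case. On a fixed Minkowski background, Tataru~\cite{Tataru} proved that wave maps of small energy are unique as limits of smooth solutions. For the coupled system, Andersson, Gudapati and Szeftel~\cite{AGS} proved global regularity in an equivariant class. Touati~\cite{Touati1} obtained a blow-up criterion at the level of $H^2$, and Luk and Van de Moortel~\cite{LVdM} treated the interaction of three impulsive waves. Our theorem shows that the analogue of Tataru's uniqueness statement fails once gravity is included, already for a free scalar field.

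\paragraph*{Null particles and their realization by waves.}
In three dimensions spacetime is flat outside matter, and a particle acts only through its holonomy~\cite{DJH}. Deser and Steif~\cite{DS} described lightlike sources by cutting Minkowski space along half-planes and regluing by null rotations. Section~\ref{sec:dust} uses a smooth version of their construction.

The approximation of null dust by high-frequency waves goes back to Choquet-Bruhat~\cite{CB} and Burnett~\cite{Burnett}. It was carried out for small solutions in polarized $U(1)$ symmetry by Huneau and Luk~\cite{HL}, and without symmetry in~\cite{LR2,Touati2}. We need a version that converts one beam on a background of large curvature and leaves a neighborhood of a singular line untouched. We prove it using a frame reduction in the style of Friedrich~\cite{Friedrich} and the method of one-phase geometric optics~\cite{JR,Gues}.

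\paragraph*{Multiscale constructions.}
Infinite chains of interactions accumulating at the initial time cause nonuniqueness in other equations. Bressan and Nguyen~\cite{BN} gave examples for sticky particles. Choi~\cite{Choi} proved nonuniqueness for the planar Euler equation with vorticity in every finite $L^p$; see also~\cite{Coiculescu,HQSZ}. As in~\cite{Choi}, we thicken point objects into small cores, let the smallest member of a finite chain decide the behavior of all the others, and pass to the limit. The alternation between even and odd indices appears in Norris's example for the coagulation equation~\cite{Norris}.

\paragraph*{Main theorem.}
On $\mathbb R^3$ with coordinates $(t,x,y)$, put
\[ u=\frac{t-x}{\sqrt2},\qquad v=\frac{t+x}{\sqrt2},\qquad \eta=-2\,du\,dv+dy^2,\qquad r=\sqrt{u^2+y^2}. \]
Let $\ell_\infty$ be the null line $\{r=0\}$. Set
\[ \cD(\varrho)=\bigl\{|t|\le\varrho/3,\ 2|t|+\sqrt{x^2+y^2}\le\varrho\bigr\},\qquad \cD=\cD(3). \]
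Let $\cH$ be the completion of $C^\infty(\cD)$ in the norm
\[ \|f\|_{\cH}=\sup_{\cD}|f|+\sup_{|s|\le1}\|\partial_{t,x,y}f\|_{L^2(\cD\cap\{t=s\})}. \]

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there are smooth solutions $(g^N,\phi^N)$ of \eqref{eq:ES} on $\cD$, $N\ge1$, with $\|g^N-\eta\|_{\cH}+\|\phi^N\|_{\cH}\le\epsilon$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item The even and odd subsequences converge in $\cH$ and in $C^\infty_{\mathrm{loc}}(\cD\setminus\ell_\infty)$. Their limits $(g^\ev,\phi^\ev)$ and $(g^\od,\phi^\od)$ solve \eqref{eq:ES} in distributions.
\item The two limits coincide for $t\le0$. In particular they have the same Cauchy data at $t=0$, and the data of the whole sequence converge to these in $(C^0\cap H^1)\times L^2$.
\item There is no $C^1$ map $\Psi$ from a neighborhood of the origin in $\{t\ge0\}$ into $\cD\cap\{t\ge0\}$ that is the identity on $\{t=0\}$ and satisfies $\Psi^*g^\od=g^\ev$.
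\end{enumerate}
The corresponding statements hold on $\cD\times\mathbb S^1$ for the vacuum metrics \eqref{eq:lift}.
\end{theorem}

\begin{remark}
The common data are smooth away from one point. In three dimensions the Ricci tensor determines the curvature, so the curvature tensors in (i) converge in $L^\infty_tL^1_{x,y}$. The theorem is local in space, and it makes no claim about data in $H^s$ for $s>1$.
\end{remark}

\subsection{The deflection of one beam by another}
Suppose that a light ray passes a thin beam of energy $m$. Its outgoing direction depends on the side on which it passes, and the two possible directions differ by an angle of order $m$. The angle does not depend on the impact parameter, provided that the ray misses the beam. The width of the beam can be chosen much smaller than $m$. Thus an arbitrarily small displacement before the encounter can cause a displacement of order $m$ after it.

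\subsection{Scales and the two cascades}
Fix a small $\delta>0$, and then a sufficiently small $\mu>0$. For $n\ge0$ put
\begin{equation}\label{eq:scales}
v_n=2^{-n},\qquad m_n=\mu^{2^n},\qquad w_n=m_{n+4}.
\end{equation}
Beam $n\ge1$ has energy of order $m_n$ and width $w_n$, and the beams accumulate on $\ell_\infty$. Beam $n$ passes beam $n+1$ at $v=v_n$, and it passes beam $n-1$ at the later value $v=v_{n-1}$.

We aim beam $n+1$ so that it would miss beam $n$ by about $m_{n+3}$ on one prescribed side. If it does pass on that side, we say that the two beams form a pair. If instead beam $n+1$ has already formed a pair with beam $n+2$, it arrives displaced by about $2^{-4n-8}m_{n+2}$ and passes on the other side. Hence
\[ (n,n+1)\text{ is a pair}\quad\Longleftrightarrow\quad(n+1,n+2)\text{ is not a pair}. \]
For finitely many beams this rule has one solution, determined by the parity of their number. For infinitely many beams it has two.

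\subsection{Waves with a common past}
We first realize both cascades exactly with null dust. We then convert the beams into scalar waves one at a time. Each conversion emits radiation, which must be kept away from the infinitely many thinner beams near $\ell_\infty$. For this reason we modify beam $n$ close to the point where it crosses the null plane $\{u=0\}$, and solve the equations in both time directions. That point is spacelike separated from $\ell_\infty$. Its causal past also lies in the region where the two cascades agree. Each conversion is therefore a perturbation problem on a smooth background, and it changes the two pasts in the same way.

Section~\ref{sec:dust} builds the dust cascades. Section~\ref{sec:frame} writes the equations in a gauge in which dust enters only the constraints. Section~\ref{sec:replace} converts one beam. Section~\ref{sec:limit} takes the limit and proves that the two spacetimes are not isometric. We use the standard theory of symmetric hyperbolic systems with smooth coefficients~\cite{Majda}: local existence, continuation while the $C^1$ norm is bounded, continuous dependence, and finite speed of propagation.

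\section{Null dust beams and the cascade}\label{sec:dust}

In this section, $f\lesssim h$ and $f=O(h)$ at index $n$ mean $|f|\le C^{n+1}h$, where $C$ is independent of $n$ and $\mu$. It may depend on the number of derivatives taken. For fixed $C$ and $\kappa>0$, the sum $\sum_nC^{n+1}m_n^\kappa$ tends to zero with $\mu$. All smallness requirements in this section follow from this fact.

\subsection{A chain of null lines}
Let $\ell_n$ be the line whose position in the $(u,y)$ plane at level $v$ is
\[ p_n(v)=(u_n(v),y_n(v))=\Bigl(\tfrac12v_n^2v-\tfrac37v_n^3,\ v_nv-\tfrac23v_n^2\Bigr). \]
Its direction $L_n=\partial_v+v_n\partial_y+\frac12v_n^2\partial_u$ is null, and
\begin{equation}\label{eq:difference}
p_n(v)-p_{n+1}(v)=(v-v_n)\bigl(\tfrac38v_n^2,\ \tfrac12v_n\bigr).
\end{equation}
Thus $\ell_n$ meets $\ell_{n+1}$ at the point $E_n$ with $(v,u,y)=(v_n,v_n^3/14,v_n^2/3)$.

The holonomy of each beam will be carried by a thin wall attached to it. The wall first points along $\partial_y$, which we call vertical, and later along $\partial_u$, which we call horizontal. It turns during one of two intervals of $v$:
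\[ [0.9v_n,0.95v_n]\quad\text{(beam $n$ is \emph{early})},\qquad [2.1v_n,2.2v_n]\quad\text{(beam $n$ is \emph{late})}. \]
Define the \emph{shadow} $S_n(v)$ to be the vertical ray from $p_n(v)$ before the turning interval, the quadrant $p_n(v)+[0,\infty)^2$ during it, and the horizontal ray from $p_n(v)$ after it.

\begin{lemma}\label{lem:shadows}
There is $c>0$ such that the following hold for $n\ge1$.
\begin{enumerate}[label=(\roman*)]
\item For every $v$ and every choice of types, $S_n(v)$ has distance at least $cv_n^3$ from the origin and from each $S_j(v)$ with $j\ge n+2$.
\item If $n$ is late, $n+1$ is early, and $|v-v_n|\ge v_n/40$, then $S_n(v)$ and $S_{n+1}(v)$ have distance at least $cv_n^3$.
\item If $n$ is early, $n+1$ is late, and $|v-v_n|\ge v_n/40$, the same bound holds outside the two turning intervals. While one of these beams turns, the other shadow lies in its quadrant, at distance at least $cv_n^3$ from the boundary.
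\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\ge n+2$. Summing \eqref{eq:difference} over $n\le i<j$ gives
\[ u_j-u_n=\tfrac38\sum(v_i-v)v_i^2,\qquad y_n-y_j=\tfrac12\sum(v-v_i)v_i, \]
and therefore
\begin{equation}\label{eq:squares}
(u_j-u_n)+\tfrac34v\,(y_n-y_j)=\tfrac38\sum(v_i-v)^2v_i.
\end{equation}
Suppose $v\le2.2v_j$. In the first sum, the term $i=n$ is at least $0.45v_n^3$. Only the last term can be negative, and it is at least $-v_n^3/80$. Since $S_n$ is vertical and $S_j\subset\{u\ge u_j\}$, the shadows are separated. Suppose $v\ge0.9v_n$. The second sum is then at least $0.1v_n^2$, while $S_j$ is horizontal and $S_n\subset\{y\ge y_n\}$. For the remaining $v$, the ray $S_n$ is vertical and $S_j$ is horizontal. Their distance is at least $\max\{u_j-u_n,y_n-y_j\}$, and the first two terms in \eqref{eq:squares} bound this below by $cv_n^3$. Letting $j\to\infty$ gives the distance from the origin.

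By \eqref{eq:difference}, both coordinates of $p_{n+1}-p_n$ are at least $cv_n^3$ for $v\le39v_n/40$, and both are at most $-cv_n^3$ for $v\ge41v_n/40$. In (ii), beam $n+1$ turns in the first range and beam $n$ in the second. In (iii) the order is reversed. Both assertions follow.
\end{proof}

\subsection{The metric of one beam}
Fix $n$ and write $m=m_n$, $w=w_n$. The coordinates
\[ V=v,\qquad Y=y-y_n(v),\qquad U=u-u_n(v)-m_{n+3}-v_nY \]
satisfy $\eta=-2\,dU\,dV+dY^2$, $\partial_V=L_n$, and $\partial_Y=\partial_y+v_n\partial_u$. The center line $\Gamma_n=\{U=Y=0\}$ is $\ell_n$ translated by $m_{n+3}\partial_u$. The beam is $K_n=\{|U|,|Y|\le w\}$. Put $R=\sqrt{U^2+Y^2}$.

Fix an even $a_*\in C_c^\infty(-1,1)$ with $\int a_*^2=1$, and set
\[ a_n=\frac{\sqrt{2m}}{w}a_*(U/w)a_*(Y/w),\qquad H(U,Y)=-\int_{-\infty}^Y(Y-Y')a_n(U,Y')^2\,dY'. \]
The plane-fronted wave
\begin{equation}\label{eq:pp}
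-2\,dU\,dV+dY^2+H\,dU^2
\end{equation}
has Ricci tensor $-\frac12H_{YY}\,dU^2=\frac12a_n^2\,dU^2$. It equals $\eta$ where $|U|\ge w$ or $Y\le-w$.

Let $f(U)$ vanish for $U\le-w$ and solve $f''=\frac12\int a_n^2\,dY$. Then $H=-2f''Y$ for $Y\ge w$, and there \eqref{eq:pp} is the pullback of $\eta$ by
\[ F_0(V,U,Y)=\Bigl(V+f'Y+\tfrac12\int_{-w}^Uf'^2,\ U,\ Y+f\Bigr). \]
This map is the identity for $U\le-w$. For $U\ge w$ we have $f=mU$, and $F_0$ is the Poincar\'e map
\[ G_n(V,U,Y)=\bigl(V+mY+\tfrac12m^2U+c_0,\ U,\ Y+mU\bigr),\qquad |c_0|\le m^2w. \]
In particular
\begin{equation}\label{eq:G}
G_n=\id+m_nJ_n+O(m_n^2),\qquad J_n=Y\partial_V+U\partial_Y.
\end{equation}
Cut the complement of $K_n$ along $\{U=0,Y<0\}$. Extend $F_0$ to the part $Y<w$ of the cut domain by $\id$ for $U<0$ and by $G_n$ for $U>0$. Then $F_0^*\eta$ equals \eqref{eq:pp} on the whole cut domain.

We now move the transition from $\id$ to $G_n$ onto the wall. Let $\chi^\uparrow$ and $\chi^\to$ be smooth functions of the angle in the cut $(U,Y)$ plane. Both equal $0$ on the side $U<0$ of the cut and $1$ on the other side. The first changes only in a sector of opening $c_1v_n^3$ about the vertical direction, and the second only in such a sector about the horizontal direction. Here $c_1>0$ is small compared with $c$. Let $s(v)$ increase from $0$ to $1$ within the middle third of the turning interval. Let $\zeta$ be a cutoff with $\zeta=0$ on $[0,3]$ and $\zeta=1$ on $[4,\infty)$. Define
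\[ F=(1-\zeta(R/w))F_0+\zeta(R/w)\Bigl[\id+\bigl((1-s)\chi^\uparrow+s\chi^\to\bigr)(G_n-\id)\Bigr]. \]
Let $\gamma_n$ be the metric \eqref{eq:pp} for $R<3w$ and $F^*\eta$ for $R>2w$. On both sides of the cut $F$ is a Poincar\'e map, so $\gamma_n$ extends across the cut by $\eta$.

On $\cD(8)\cap\{R\ge2w\}$ we have $|\partial^i(F-\id)|\lesssim mR^{1-i}$. Together with the formula for $H$, this gives
\begin{equation}\label{eq:one-beam}
|\partial^i(\gamma_n-\eta)|\lesssim m_n(R+w_n)^{-i},\qquad i\ge0.
\end{equation}
Thus $\gamma_n$ is a smooth Lorentzian metric that is flat outside $K_n$. The tensor $\gamma_n-\eta$ is supported in the core $\{R\le4w\}$ together with the vertical sector before the turn, the horizontal sector after it, and the two sectors and the quadrant between them during it. In that quadrant, outside the core and the sectors,
\begin{equation}\label{eq:T}
\gamma_n=T_n^*\eta,\qquad T_n=\id+(1-s(v))(G_n-\id).
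\end{equation}
The map $T_n$ is defined everywhere. It equals $G_n$ before the turn and $\id$ after it.

\subsection{Pairs of beams and their superposition}
For the pair $(n,n+1)$, take beam $n$ early and beam $n+1$ late, and define
\begin{equation}\label{eq:pair}
\begin{gathered}
A_n=G_n^{-1}T_n,\qquad B_n=G_nG_{n+1}^{-1}T_{n+1}G_n^{-1},\\
h_n=B_n^*(\gamma_n-\eta)+A_n^*(\gamma_{n+1}-\eta).
\end{gathered}
\end{equation}
Both maps are $\id+O(m_n)$ with all derivatives. The map $A_n$ changes from $\id$ to $G_n^{-1}$ while beam $n$ turns, and $B_n$ changes from $\id$ to $G_nG_{n+1}^{-1}G_n^{-1}$ while beam $n+1$ turns. There is no beam $0$, so we set $\gamma_0=\eta$ and $G_0=T_0=\id$.

Let $\mathcal I=\{1,2,\ldots\}\cup\{\ev,\od\}$ be the compact space in which the even integers converge to $\ev$ and the odd integers to $\od$. Put
\[ g_0^N=\eta+\sum_{\substack{0\le n\le N\\ n\equiv N\ (2)}}h_n,\qquad g_0^\ev=\eta+\sum_{n\text{ even}}h_n,\qquad g_0^\od=\eta+\sum_{n\text{ odd}}h_n. \]
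The metric $g_0^N$ contains the beams $1,\ldots,N+1$. From now on, the beam $K_n$, its center line $\Gamma_n$, and its coordinates $(V_n,U_n,Y_n)$ are those pulled back by the maps in \eqref{eq:pair}. They depend only on the parity of the index $\iota\in\mathcal I$. Finally, put
\[ Q=\{u>0,\ v>0\}\subset\{t>0\}. \]

\begin{proposition}\label{prop:dust}
If $\mu$ is small enough, the following hold on $\cD(7)$.
\begin{enumerate}[label=(\roman*)]
\item The beams of $g_0^\iota$ are disjoint. Away from $\ell_\infty$, the metric is smooth, has the form \eqref{eq:pp} near each beam, and is flat elsewhere.
\item We have $\|g_0^\iota-\eta\|_\cH\le\delta$ and $|g_0^\iota-\eta|\le\delta r^2$. The map $\iota\mapsto g_0^\iota$ is continuous into $\cH$ and into $C^\infty_{\mathrm{loc}}(\cD(7)\setminus\ell_\infty)$.
\item Outside $Q$, the metrics $g_0^\ev$ and $g_0^\od$ agree, and so do their beams and beam coordinates. The part of $K_n$ with $v\ge0.9v_n$ lies in $Q$.
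\item Let $n\ge2$ be even. In $g_0^\ev$, the curves $\Gamma_n,\Gamma_{n+1}$ are straight for $|v-v_n|\le v_n/40$, have directions $L_n+O(m_n)$ and $L_{n+1}+O(m_n)$, and pass within $O(m_{n+3})$ of $E_n$. In $g_0^\od$ we have $m_{n+2}\lesssim\operatorname{dist}(\Gamma_n,\Gamma_{n+1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $c_1$ and $\mu$, the term belonging to beam $n$ is supported, at each level $v$, within $cv_n^3/4$ of $S_n(v)$. The maps $A,B$ change $v$ slightly, but $s$ is constant near the ends of the turning interval, so this causes no difficulty. By Lemma~\ref{lem:shadows}, two supports can meet only when one member of a pair turns, or near an encounter $E_n$.

\emph{The turns.} While beam $n$ of the pair $(n,n+1)$ turns, $B_n=\id$. The second term of $h_n$ is then supported where \eqref{eq:T} holds, and there $\gamma_n=A_n^*\eta$. Hence $\eta+h_n=A_n^*\gamma_{n+1}$ near this support, and $\eta+h_n=\gamma_n$ elsewhere. While beam $n+1$ turns, $A_n=G_n^{-1}$. The first term is supported where $A_n^*\gamma_{n+1}=(T_{n+1}G_n^{-1})^*\eta=B_n^*\eta$. Hence $\eta+h_n=B_n^*\gamma_n$ near that support, and $\eta+h_n=A_n^*\gamma_{n+1}$ elsewhere. At all other levels $A_n$ and $B_n$ are Poincar\'e maps.

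\emph{The encounters.} Let $|v-v_n|\le v_n/40$. One of the beams $n,n+1$ has a horizontal wall and the other a vertical wall. Each has been moved by a Poincar\'e map of the form $\id+O(m_n)$. Let $\nu$ be the linear form with $\nu(\partial_u)=1$ that annihilates the directions of both center lines. Then
\[ \nu=\nu_n+O(m_n),\qquad \nu_n=du-\tfrac34v_n\,dy+\tfrac14v_n^2\,dv. \]
The form $\nu$ increases along the horizontal sector and decreases along the vertical sector. Let $D$ be its value on the center line with the horizontal wall minus its value on the other center line. The cores have radius $O(m_{n+4})$, so the supports are disjoint if $D\ge m_{n+3}/2$.

Suppose first that $(n,n+1)$ is a pair. Beam $n$ has the horizontal wall and passes through $E_n+m_{n+3}\partial_u$. Beam $n+1$ passes through $G_n(E_n+m_{n+4}\partial_u)$. Since $|G_n-\id|\lesssim m_n(R+w_n)$, we get
\begin{equation}\label{eq:D1}
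D=m_{n+3}+O(m_nm_{n+3}).
\end{equation}
Otherwise $(n+1,n+2)$ is a pair. Beam $n$ has not yet been moved. Beam $n+1$ has the horizontal wall, and by \eqref{eq:G} it has been moved by
\[ B_{n+1}^{-1}=G_{n+1}G_{n+2}G_{n+1}^{-1}=\id+m_{n+2}J_{n+2}+O(m_nm_{n+2}). \]
In the original coordinates of beam $n+2$, the point $E_n$ has $Y=v_n^2/8$ and $U=v_n^3/64-m_{n+5}$. Also $\nu_n(\partial_V)=3v_n^2/32$ and $\nu_n(\partial_Y)=-v_n/2$. Therefore
\begin{equation}\label{eq:D2}
D=\Bigl(\frac3{256}-\frac1{128}\Bigr)v_n^4m_{n+2}+O(m_nm_{n+2})=\frac{v_n^4}{256}m_{n+2}+O(m_nm_{n+2}).
\end{equation}
In both cases the supports are disjoint. A given point off $\ell_\infty$ might still be a limit of supports of infinitely many terms. Near such a point the series converges in $C^\infty$, as shown next, and its partial sums are flat. This proves (i). The computations above and Lemma~\ref{lem:shadows}(ii) also prove (iv).

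\emph{The bounds.} The beams are transversal to the time slices, so \eqref{eq:one-beam} gives
\[ \|h_n\|_\cH\lesssim m_n\sqrt{\log(1/w_{n+1})}\lesssim m_n^{1/2}. \]
On the support of $h_n$ we have $1\lesssim r$ by Lemma~\ref{lem:shadows}(i), and hence $|h_n|\lesssim m_nr^2$. Beam $n$ lies in $\{r\le Cv_n\}$. On a compact set disjoint from $\ell_\infty$, all derivatives of $h_n$ are therefore $O(m_n)$ for large $n$. Summing proves (ii).

For $v\le0.9v_n$, the tensor $h_n$ is the sum of the terms of two unmoved beams with vertical walls. For $v\ge0.9v_n$, we have $u_j(v)\ge3v_j^3/140$ for $j=n,n+1$. There both $h_n$ and that sum are supported in $Q$, if $c_1$ and $\mu$ are small. Outside $Q$, both infinite metrics thus equal $\eta$ plus the terms of all unmoved beams with vertical walls. This proves (iii).
\end{proof}

\section{Frame equations in a comoving gauge}\label{sec:frame}

Let $e^0,e^1,e^2$ be a coframe with dual frame $e_a$, and let $\omega^{ab}=-\omega^{ba}$ be connection forms. Indices are moved with $\eta_{ab}=\operatorname{diag}(-1,1,1)$. Write $D$ for the exterior covariant derivative and $\nabla_a$ for the covariant derivative along $e_a$. The torsion is $\Theta^a=De^a$ and the curvature is $R^{ab}$. Let $\psi_a$ be three functions, and set
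\[ \alpha=\psi_ae^a,\qquad \mathsf T_{ab}=\psi_a\psi_b-\tfrac12\eta_{ab}\psi^c\psi_c,\qquad \sigma_b=\tfrac12\epsilon_{bcd}\,e^c\wedge e^d, \]
\[ \mathcal T_a=\mathsf T_a{}^b\sigma_b,\qquad \mathcal G_a=\pm\tfrac12\epsilon_{abc}R^{bc}. \]
The sign is chosen so that, for $\Theta=0$, the coefficients of $\mathcal G_a$ in the basis $\sigma_b$ form the Einstein tensor of $g=\eta_{ab}e^ae^b$.

Fix a vector field $X$ with $dt(X)>0$. Our gauge prescribes the functions $\xi^a=e^a(X)$ and $\omega^{ab}(X)$. The unknown is $W=(\mathcal A,\psi)$, where $\mathcal A$ consists of the spatial components of $e$ and $\omega$. The evolution equations are
\begin{gather}
\iota_X\Theta^a=0,\qquad \iota_X(\mathcal G_a-\mathcal T_a)=0,\label{eq:gravity}\\
\nabla_0\psi_0-\nabla_1\psi_1-\nabla_2\psi_2=0,\qquad \nabla_0\psi_i-\nabla_i\psi_0=0\quad(i=1,2).\label{eq:scalar}
\end{gather}
By Cartan's formula, \eqref{eq:gravity} says that $X\mathcal A$ is a given smooth function of the point and of $W$.

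Write \eqref{eq:scalar} as $\mathsf B^a\nabla_a\psi=0$. The matrices $\mathsf B^a$ are constant and symmetric, and $\mathsf B(k)=\mathsf B^ak_a$ has eigenvalues $k_0$ and $k_0\pm(k_1^2+k_2^2)^{1/2}$. If $X$ is causal and $dt$ is timelike, the system is therefore symmetric hyperbolic, and disturbances propagate within the light cones of $g$. For a null covector $k$,
\begin{equation}\label{eq:B}
\ker\mathsf B(k)=\mathbb Rk,\qquad k^{\mathsf T}\mathsf B^ak=-2k_0k^a.
\end{equation}

Call an open set \emph{comoving} if $\xi_a\xi^a=0$ and $D\xi^a(X)=0$ on it. These conditions involve only the prescribed functions.

\begin{lemma}\label{lem:transport}
On a comoving set, the first equation in \eqref{eq:gravity} implies $\mathcal L_X(\xi_ae^a)=0$. Both equations together imply $\mathcal L_X(\xi_a\Theta^a)=0$.
\end{lemma}

\begin{proof}
Cartan's formula and the antisymmetry of $\omega$ give
\[ \xi_a\,\iota_X\Theta^a=\mathcal L_X(\xi_ae^a)-D\xi_a(X)\,e^a-\tfrac12d(\xi_a\xi^a). \]
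This proves the first claim. The first Bianchi identity and the symmetry of $\mathsf T$ give
\begin{equation}\label{eq:bianchi}
D\Theta^a=R^a{}_b\wedge e^b=\pm\epsilon^{ab}{}_c\,(\mathcal G_b-\mathcal T_b)\wedge e^c.
\end{equation}
Hence $\mathcal L_X(\xi_a\Theta^a)=\iota_X(D\xi_a\wedge\Theta^a+\xi_aD\Theta^a)=\pm\epsilon^{abc}\xi_a\xi_c(\mathcal G_b-\mathcal T_b)=0$.
\end{proof}

Dust moving along $X$ is described by a fixed closed two-form $\varpi$ with $\iota_X\varpi=0$, supported in a comoving set. The constraint quantities are $Z=(\Theta,\mathcal E,\varkappa)$, where
\[ \mathcal E_a=\mathcal G_a-\mathcal T_a-\xi_a\varpi,\qquad \varkappa=\nabla_1\psi_2-\nabla_2\psi_1. \]
For a solution of \eqref{eq:scalar},
\begin{equation}\label{eq:dalpha}
d\alpha=\varkappa\,e^1\wedge e^2+\psi_a\Theta^a.
\end{equation}

\begin{lemma}\label{lem:constraints}
For a solution of \eqref{eq:gravity}--\eqref{eq:scalar}, the quantities $\mathcal L_X\Theta$, $\mathcal L_X\mathcal E$, and $e_0(\varkappa)$ are linear combinations of the components of $Z$. The coefficients are smooth functions of the point, $W$, and $\Theta$, except for one term $D\psi_a\wedge\Theta^a$ in the equation for $\varkappa$.

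If $Z=0$, then locally $\alpha=d\phi$ with $\Box_g\phi=0$, and
\[ \Ric(g)=d\phi\otimes d\phi+\rho\,X^\flat\otimes X^\flat,\qquad\text{where }\rho\,\iota_X\vol_g=\varpi. \]
\end{lemma}

\begin{proof}
A three-form vanishes if its contraction with $X$ does. Thus $\epsilon^{ab}{}_c\,\xi_b\varpi\wedge e^c=0$ and $D(\xi_a\varpi)=0$. By \eqref{eq:bianchi} and the second Bianchi identity $D\mathcal G_a=0$,
\[ D\Theta^a=\pm\epsilon^{ab}{}_c\,\mathcal E_b\wedge e^c,\qquad D\mathcal E_a=-(\nabla^b\mathsf T_{ab})\vol-\mathsf T_a{}^b\epsilon_{bcd}\,\Theta^c\wedge e^d. \]
By \eqref{eq:scalar}, $\nabla^b\mathsf T_{ab}=\psi^b(\nabla_b\psi_a-\nabla_a\psi_b)$ is a multiple of $\varkappa$. Since $\iota_X\Theta=\iota_X\mathcal E=0$, contraction with $X$ gives the first two equations. The exterior derivative of \eqref{eq:dalpha} is
\[ e_0(\varkappa)\vol=-\varkappa\,d(e^1\wedge e^2)-D\psi_a\wedge\Theta^a-\psi_aD\Theta^a, \]
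and $de^a=\Theta^a-\omega^a{}_b\wedge e^b$. This is the third equation.

If $Z=0$, the connection is that of $g$, and $\alpha$ is closed and divergence-free. The Einstein tensor is $\mathsf T_{ab}+\rho\xi_a\xi_b$, because $\xi^b\sigma_b=\iota_X\vol$. Removing the trace gives the formula for $\Ric$.
\end{proof}

The forms $\Theta$ and $\mathcal E$ are annihilated by $X$. By \eqref{eq:dalpha}, $Z$ therefore vanishes on a spacelike time slice as soon as the restrictions of $\Theta$, $\mathcal E$, and $d\alpha$ to that slice vanish.

\section{Wave approximation of a dust beam}\label{sec:replace}

Put $\cD_n=\cD(3+4v_n)$. A \emph{family of level $n$} consists of pairs $(g^\iota,\phi^\iota)$, $\iota\in\mathcal I$, depending continuously on $\iota$ in $C^\infty_{\mathrm{loc}}(\cD_n\setminus\ell_\infty)$, such that
\begin{gather}
\Box_g\phi=0,\qquad \Ric(g)=d\phi\otimes d\phi+\sum_{j>n}\frac{a_j^2}{2\sqrt{|\det g|}}\,dU_j\otimes dU_j,\label{eq:level}\\
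g(\partial_{V_j},\cdot)=-dU_j\quad\text{near }K_j,\qquad j>n.\label{eq:optical}
\end{gather}
Only the beams present in $g_0^\iota$ are included, and each determinant is taken in the coordinates of its beam. The neighborhoods in \eqref{eq:optical} are independent of $\iota$ in those coordinates. By Proposition~\ref{prop:dust}, $(g_0^\iota,0)$ is a family of level $0$. The times $t_1>t_2>\cdots>0$ in the next statement are fixed in Lemma~\ref{lem:strip}.

\begin{proposition}\label{prop:replace}
Let $(\bar g^\iota,\bar\phi^\iota)$ be a family of level $n-1$ with $|\bar g^\iota-\eta|\le2\delta r^2$. Assume that its members $\ev$ and $\od$ agree on $\{t\le t_n\}\setminus Q$. There is $r_*>0$ such that, for every $\varepsilon>0$, there is a family $(\bar g^\iota+\Delta g^\iota,\bar\phi^\iota+\Delta\phi^\iota)$ of level $n$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The increments vanish for $r\le r_*$ and depend continuously on $\iota$ in $C^\infty(\cD_n)$.
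\item With an absolute constant $C$,
\[ \|\Delta g\|_{C^1}+\|\Delta\phi\|_{C^0}+\|(\Delta g,\Delta\phi)\|_{C^n(\cD_n\setminus K_n)}\le\varepsilon,\qquad \|\Delta\phi\|_\cH\le\varepsilon+Cm_n^{1/2}. \]
\item The increments for $\ev$ and $\od$ agree on $\{t\le t_{n+1}\}$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. The finitely many members that do not contain beam $n$ receive zero increments. For the others, we drop $\iota$ and write $K,V,U,Y$ for the beam $K_n$ and its coordinates. The wavelength $\lambda>0$ is chosen last. Implicit constants may depend on $n$ and on the family, but not on $\lambda$.

\subsection{Causal separation from the singular line}
Let $\beta=10^{-3}$ and define
\[ \tau_i=u+\beta(v+i)r^2,\qquad i=0,1,2. \]
On $\cD(7)$ we have $|u|,|v|\le5$, and therefore
\[ \eta^{-1}(d\tau_i,d\tau_i)=-2\beta r^2\bigl(1+2\beta(v+i)u\bigr)+4\beta^2(v+i)^2y^2\le-\beta r^2. \]
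Take $\delta$ small. For every metric with $|g-\eta|\le2\delta r^2$, each $\tau_i$ is then a time function away from $\ell_\infty$, and causal curves have coordinate speed at most $3/2$. All $\tau_i$ vanish on $\ell_\infty$, and $\tau_0>0$ on $Q$.

\begin{lemma}\label{lem:strip}
There are times $t_n$ with $0.79v_n<\sqrt2\,t_n<0.9v_n$ such that the slice $\Sigma=\{t=t_n\}$ contains an embedded closed strip with coordinates $z_1\ge0$ and $|z_2|\le1$ and the following properties. The strip contains $K\cap\Sigma$ in its interior, and $dz_1=dU$ near that set. It lies in $\{\tau_0<0<\tau_2\}$, meets no beam $K_j$ with $j>n$, and runs out to the boundary of $\cD(7)$. It is the same for all $\iota$.
\end{lemma}

\begin{proof}
For $v\le0.9v_n$, beam $n$ has not been moved. On its center line, $\tau_1<0$ at $v=0.8v_n$, where $u_n=-v_n^3/35$, and $\tau_1>0$ at $v=0.9v_n$. Choose a zero $P_n$ between them, and let $t_n=t(P_n)$. The bounds on $t_n$ follow, and $y(P_n)\ge v_n^2/8$.

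Since $(\partial_u-\partial_v)\tau_1>0$, the set $\Sigma\cap\{\tau_1=0\}$ is a graph over $y$. Its part with $y\ge y(P_n)$ joins $P_n$ to the boundary, and on it $\tau_2=-\tau_0=\beta r^2\ge\beta v_n^4/64$. The cross-section $K\cap\Sigma$ is a square in the coordinates $(U,Y)$, and its side $2w_n$ is much smaller than this bound. Enlarge the square slightly and prolong it from one of its sides $U=\mathrm{const}$ by a thin band along the graph.

For $j>n$, the part of $K_j$ with $v\le0.9v_j$ has $\sqrt2\,t<v_n/2$. Hence $K_j\cap\Sigma\subset Q$ by Proposition~\ref{prop:dust}(iii), and it misses the strip.
\end{proof}

Choose $c_*>0$ such that $\tau_2\ge c_*$ and $\tau_0\le-c_*$ on the strip. The causal future and past of the strip lie in
\begin{equation}\label{eq:J}
\mathcal J=\{t\ge t_n,\ \tau_2\ge c_*\}\cup\{t\le t_n,\ \tau_0\le-c_*\}.
\end{equation}
This closed set misses $\ell_\infty$. Fix $r_*>0$ with $r>3r_*$ on $\mathcal J\cap\cD(7)$.

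We solve all Cauchy problems from $\Sigma$ in lenses
\[ \{|t|\le T,\ 2|t-t_n|+\sqrt{x^2+y^2}\le\varrho\}. \]
Since $t_n<v_n$, there is such a lens in the interior of $\cD_{n-1}$ that contains a neighborhood of $\cD_n$. We shrink it slightly when needed. Its boundary is spacelike, and within it $K\subset\mathcal J$.

To obtain a smooth background, multiply $\bar g-\eta$ and $\bar\phi$ by a cutoff in $r$ that vanishes near $0$ and equals one for $r\ge r_*$. Apply Gram--Schmidt to $(\partial_t,\partial_x,\partial_y)$. Let $\bar W$ consist of the resulting coframe, its Levi-Civita connection, and $\bar\psi_a=\bar e_a\bar\phi$.

Only finitely many beams meet $\{r\ge r_*\}$. By \eqref{eq:optical}, each $\partial_{V_j}$ with $j\ge n$ is a null gradient field near $K_j$, and so it is geodesic. Taking convex combinations with $\partial_t$, choose a smooth future causal field $X$ with
\[ X=\partial_t\quad\text{for }r\le r_*,\qquad X=\partial_{V_j}\quad\text{near }K_j\cap\{r\ge2r_*\},\quad j\ge n. \]
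We use the same cutoff functions of $r$ and of the beam coordinates for every $\iota$. Prescribe $e(X)$ and $\omega(X)$ to have their background values.

For $r>2r_*$, the background solves \eqref{eq:gravity}--\eqref{eq:scalar}. It has $Z=0$ for the dust form $\sum_{j\ge n}\varpi_j$, where $\varpi_j=\pm\frac12a_j^2\,dU_j\wedge dY_j$ with the sign given by the orientation. For $r\le2r_*$ it solves the evolution equations with a smooth source. We keep this source in the equations. By finite speed of propagation, a solution whose data equal $\bar W$ outside the strip equals $\bar W$ outside $\mathcal J$. The cutoff and the source therefore have no effect on the increments. From now on, $Z$ is defined with
\[ \varpi=\sum_{j>n}\varpi_j. \]

\subsection{The leading profile}
A \emph{profile} is a smooth function of the spacetime point and of $\vartheta\in\mathbb R/2\pi\mathbb Z$ that is independent of $\vartheta$ outside $K$. Its mean in $\vartheta$ is denoted by $\langle\cdot\rangle$. We seek a formal series of profiles $W=\sum_{i\ge0}\lambda^iW_{(i)}$, to be evaluated at $\vartheta=U/\lambda$. On such series, $d$ acts as $d+\lambda^{-1}dU\wedge\partial_\vartheta$.

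Put $k_a=-\xi_a$. Near $K$ we will impose
\begin{equation}\label{eq:phase}
k_ae^a=dU,\qquad\text{equivalently}\qquad e_a(U)=k_a.
\end{equation}
This identity holds for the background. By Lemma~\ref{lem:transport}, it holds for any exact or formal solution of \eqref{eq:gravity} whose data satisfy it. Using \eqref{eq:phase} and $X(U)=0$, the formal equations become
\begin{equation}\label{eq:formal}
\mathcal N(W)+\lambda^{-1}\bigl(0,\mathsf B(k)\partial_\vartheta\psi\bigr)=0.
\end{equation}
Here $\mathcal N$ is the original system with $\vartheta$ treated as a parameter. Let $\Pi$ be the Euclidean projection onto $\mathbb Rk$, and define
\[ \PP(\mathcal A,\psi)=\bigl(\mathcal A,\ \langle\psi\rangle+\Pi(\psi-\langle\psi\rangle)\bigr). \]
By \eqref{eq:B}, the singular operator in \eqref{eq:formal} vanishes on the range of $\PP$ and is invertible on its kernel.

\begin{lemma}\label{lem:leading}
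Let $\tilde a=a_n|\det\bar g|^{-1/4}$. There are smooth functions $q^a$ and $q^{ab}$, supported in $K$ and vanishing on $\Sigma$, with $k_aq^a=0$, such that
\[ e^a_{(0)}=\bar e^a+\cos\vartheta\,q^a\,dU,\qquad \omega^{ab}_{(0)}=\bar\omega^{ab}+\cos\vartheta\,q^{ab}\,dU,\qquad \psi_{(0)}=\bar\psi+\tilde a\cos\vartheta\,k \]
satisfies $\PP W_{(0)}=W_{(0)}$ and $\PP\mathcal N(W_{(0)})=0$.
\end{lemma}

\begin{proof}
Freeze $\vartheta$ and insert the ansatz in \eqref{eq:gravity}. The expressions $\iota_X\Theta$ and $\iota_X\mathcal G$ are affine in $(e,\omega)$, and $\iota_X\mathcal T_a=\mathsf T_a{}^b\epsilon_{bcd}\xi^ce^d$. Multiples of $k^b$ do not contribute to the last expression. Modulo such multiples,
\[ \mathsf T_a{}^b-\bar{\mathsf T}_a{}^b=\tilde a\cos\vartheta\,(k_a\bar\psi^b-\delta_a^b\,k_c\bar\psi^c). \]
For fixed $a$ this vector is orthogonal to the null vector $\xi$, so its vector product with $\xi$ is parallel to $\xi$. Its contribution is thus a multiple of $\tilde a\cos\vartheta\,k_de^d$. Replace $k_de^d$ by $dU$. After the background equations are subtracted, every term contains exactly one factor $\cos\vartheta\,dU$. We obtain a linear system of ordinary differential equations along $X$ for $(q^a,q^{ab})$, with source supported in $K$. Solve it with zero data on $\Sigma$. The first part of Lemma~\ref{lem:transport} gives \eqref{eq:phase}. This justifies the replacement and shows that $k_aq^a=0$.

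Put $q=q^a\bar e_a$, so that $q(U)=0$. The dual frame is $\bar e_a-\cos\vartheta\,k_aq$, and hence
\begin{equation}\label{eq:nabla}
\nabla_a=\bar\nabla_a+\cos\vartheta\,k_a\mathcal M,\qquad (\mathcal M\psi)_b=-\bar\nabla_q\psi_b-q^c{}_b\psi_c.
\end{equation}
By \eqref{eq:phase}, $k_a\Theta^a=-Dk_a\wedge e^a$. This form vanishes at points of $\Sigma$, where the coframe and connection are those of the background. It vanishes everywhere by the second part of Lemma~\ref{lem:transport}. Thus $\nabla_ak_b$ is symmetric, and \eqref{eq:nabla} shows that $\mathcal Mk$ is parallel to $k$. Consequently $\mathsf B(k)\mathcal M(\tilde ak)=0$, and near $K$
\[ \mathsf B^a\nabla_a\psi_{(0)}=\cos\vartheta\,\bigl[\mathsf B^a\bar\nabla_a(\tilde ak)+\mathsf B(k)\mathcal M\bar\psi\bigr]. \]
This has mean zero. By \eqref{eq:B} and the symmetry of $\bar\nabla k$, the Euclidean product of the bracket with $k$ is $k_0(2X\tilde a+\tilde a\operatorname{div}_{\bar g}X)$. It vanishes because $\operatorname{div}_{\bar g}X=\partial_V\log\sqrt{|\det\bar g|}$ and $\partial_Va_n=0$.
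\end{proof}

\subsection{Solving the constraints along the strip}
In this subsection all forms are restricted to $\Sigma$. For $e$ close to $\bar e$, near $K$ there is a unique null vector $\widehat\xi$ close to $\xi$ with $\widehat\xi_ae^a=-dU$. This follows from the implicit function theorem, since $X$ is transversal to $\Sigma$. Choose a Lorentz matrix $\Lambda$, depending smoothly on the point and on $e$, such that $\Lambda\widehat\xi=\xi$ near $K$. We require $\Lambda=1$ when $e=\bar e$, and also outside a neighborhood of $K\cap\Sigma$ in the strip. Put $\widehat\xi=\Lambda^{-1}\xi$ everywhere.

Let $\pi$ be a function supported in $K\cap\Sigma$. Define $\psi$ as a function of $e$ by the three linear equations
\begin{equation}\label{eq:psi-data}
\psi_ae^a=d\bigl(\bar\phi+\lambda\tilde a\sin(U/\lambda)\bigr),\qquad \psi_a\widehat\xi^a=X\bar\phi+\pi.
\end{equation}
Keep the components $\mathcal A(\partial_{z_1})$ equal to those of the background. On the strip, the constraints $\Theta=0$ and $\mathcal G=\mathcal T$ are then ordinary differential equations for $\mathcal A_2=\mathcal A(\partial_{z_2})$:
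\begin{equation}\label{eq:ode}
\partial_{z_1}\mathcal A_2=\mathcal F(z_1,z_2,U/\lambda,\lambda,\pi,\mathcal A_2),\qquad \mathcal A_2=\bar{\mathcal A}_2\quad\text{at }z_1=0.
\end{equation}
The function $\mathcal F$ is smooth and periodic in its third argument. The solution equals the background near the edges $z_1=0$ and $z_2=\pm1$, so it extends by the background to the rest of $\Sigma$. Finally, apply the gauge transformation $\Lambda$ to $(e,\omega,\psi)$, and call the result $W_\Sigma$. The constraints are gauge invariant. Thus $W_\Sigma$ satisfies the constraints and \eqref{eq:phase}, and $\xi^a\psi_a=X\bar\phi+\pi$.

The same construction applies to a formal series $\pi=\sum_{i\ge1}\lambda^i\pi_{(i)}$ of profiles. At $\lambda=0$ and $e=\bar e$, equation \eqref{eq:psi-data} gives $\psi=\bar\psi+\tilde a\cos\vartheta\,k$, and
\[ \langle\mathsf T_{ab}\rangle=\bar{\mathsf T}_{ab}+\tfrac12\tilde a^2k_ak_b. \]
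The last term is exactly the dust of beam $n$. Hence the background solves the averaged version of \eqref{eq:ode}, and we take it as the coefficient of order zero. At order $\lambda^i$ the equation reads
\[ \partial_\vartheta\mathcal A_{2,(i+1)}+\partial_{z_1}\mathcal A_{2,(i)}=\mathcal F_{(i)}. \]
For $i\ge1$ its mean is a linear differential equation for $\langle\mathcal A_{2,(i)}\rangle$. For $i\ge0$ its oscillating part determines that of $\mathcal A_{2,(i+1)}$.

The torsion equation does not contain $\psi$, so $\partial_\vartheta e_{(1)}=0$. Therefore $\Lambda-1$ and $d\Lambda$ are both $O(\lambda)$. We conclude that $W_{\Sigma,(0)}=W_{(0)}|_\Sigma$, and that $W_{\Sigma,(i)}$ depends only on $\pi_{(1)},\ldots,\pi_{(i)}$.

\subsection{The complete expansion}
We choose $\pi$ so that the data launch no oscillating wave in the opposite direction.

\begin{lemma}\label{lem:expansion}
There are formal series $\pi$ and $W$, with leading term $W_{(0)}$ from Lemma~\ref{lem:leading}, such that $W$ solves \eqref{eq:formal} and $W|_\Sigma=W_\Sigma$. The coefficients $W_{(i)}$, $i\ge1$, are supported in $\mathcal J$.
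\end{lemma}

\begin{proof}
\emph{The recursion.} Suppose the coefficients of order less than $i$ are known. The part of \eqref{eq:formal} of order $\lambda^{i-1}$ in the kernel of $\PP$ determines $(1-\PP)W_{(i)}$. Let $\pi_{(i)}$ be the contraction of its $\psi$ component with $\xi$ on $\Sigma$. This determines $W_{\Sigma,(i)}$. Applying $\PP$ at order $\lambda^i$ gives a linear system for $\PP W_{(i)}$ with known source.

Write $\PP W_{(i)}=(\mathcal A_{(i)},\langle\psi_{(i)}\rangle+fk)$, where $\langle f\rangle=0$. By \eqref{eq:nabla} and \eqref{eq:B}, the principal part of this system is
\[ X\mathcal A_{(i)},\qquad \mathsf B^a\bar e_a\langle\psi_{(i)}\rangle,\qquad 2k_0Xf. \]
All remaining terms involve only multiplication by profiles and averaging in $\vartheta$. Picard iteration therefore gives a unique smooth solution in the lens with data $\PP W_{\Sigma,(i)}$. The oscillating parts are transported along $X$ and stay in $K$. Finite speed of propagation gives support in $\mathcal J$.

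\emph{The remaining component of the data.} By construction, the frame and connection components of $W|_\Sigma$ and $W_\Sigma$ agree. Thus \eqref{eq:phase} holds, and $W$ is a formal solution of the original evolution equations. The difference $\psi'$ of the $\psi$ components on $\Sigma$ satisfies
\[ \langle\psi'\rangle=0,\qquad \Pi\psi'=0,\qquad \xi^a\psi'_a=0. \]
Suppose that $\psi'_{(i)}$, $i\ge1$, is its first nonzero coefficient. The two-form $dU\wedge\partial_\vartheta\psi'_{(i)a}\bar e^a$ is then nonzero and has mean zero. It is annihilated by $X$, so its restriction to $\Sigma$ is nonzero as well. Since $W_\Sigma$ satisfies the constraints, \eqref{eq:dalpha} gives on $\Sigma$
\[ \Theta=0,\qquad \mathcal E=O(\lambda^i),\qquad \varkappa\,e^1\wedge e^2=\lambda^{i-1}dU\wedge\partial_\vartheta\psi'_{(i)a}\bar e^a+O(\lambda^i). \]
Hence $Z=O(\lambda^{i-1})$ on $\Sigma$, and $\varkappa_{(i-1)}$ depends on $\vartheta$.

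Work in a small lens around $K\cap\Sigma$. The series $Z$ has no term of order $\lambda^{-1}$, because the oscillating parts of $e_{(0)}$, $\omega_{(0)}$, and $\alpha_{(0)}$ are multiples of $dU$. Also $dU\wedge\Theta^a=0$, since both factors are annihilated by $X$. The only singular term in the system of Lemma~\ref{lem:constraints} is therefore $\lambda^{-1}k_0\partial_\vartheta\varkappa$.

Let $Z_{(i')}$ be the first nonzero coefficient in the small lens. The singular term shows that $\varkappa_{(i')}$ is independent of $\vartheta$, so $i'<i-1$. After averaging the equation for $\varkappa$, we find that $Z_{(i')}$ solves a homogeneous linear transport system along $X$ and $\bar e_0$. Its data vanish, so $Z_{(i')}=0$. This contradiction proves $\psi'=0$.
\end{proof}

\subsection{The exact solution}
Put $M=n+8$ and $l=n+5$. Write $O_*(\lambda^p)$ for a function that is $O(\lambda^p)$ together with its derivatives $(\lambda\partial)^\gamma$ of the finitely many orders used below. Truncate $W$ and $\pi$ after order $M$ and set $\vartheta=U/\lambda$. The resulting function $W^M$ solves the evolution equations up to $O_*(\lambda^M)$. It satisfies \eqref{eq:phase} exactly, because that identity is linear in $e$.

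Solve \eqref{eq:ode} exactly with the truncated $\pi$. The truncated formal solution satisfies \eqref{eq:ode} up to $O_*(\lambda^M)$, and $\mathcal F$ is uniformly Lipschitz in $\mathcal A_2$. By Gronwall's inequality, the exact solution exists along the whole strip for small $\lambda$. After the gauge transformation, it gives exact data
\[ W_\Sigma=W^M|_\Sigma+O_*(\lambda^{M-1}). \]
From now on, $W$ denotes the exact solution of the evolution equations with these data.

The coframe of $W^M$ oscillates with amplitude of order one. We remove this oscillation by the map
\[ \Phi_1=\id-\lambda\sin(U/\lambda)\,q, \]
written in beam coordinates. It is the identity on $\Sigma$ and outside $K$. It preserves $U$ and is $C^1$-close to the identity on each level set of $U$, so it is a diffeomorphism onto its image. Its differential is $1-\cos(U/\lambda)\,q\otimes dU+O_*(\lambda)$. Hence
\begin{equation}\label{eq:straight}
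\Phi_1^*e^{M,a}=\bar e^a+O_*(\lambda),\qquad \Phi_1^*X=X+O_*(\lambda).
\end{equation}

\begin{lemma}\label{lem:exact}
For small $\lambda$, the function $\mathsf w=(W-W^M)\circ\Phi_1$ exists and is smooth in a fixed lens containing a neighborhood of $\cD_n$. It satisfies $\|\mathsf w\|_{C^{n+3}}=O(\lambda^3)$.
\end{lemma}

\begin{proof}
Subtract the equations for $W$ and $W^M$. The only term that contains a derivative of $W^M$ is $\mathsf B^a(e_a-e_a^M)(\psi^M)$. Both frames satisfy \eqref{eq:phase}, so $(e_a-e^M_a)(U)=0$ near $K$. Thus this term contains no factor $\lambda^{-1}$. After composition with $\Phi_1$, we obtain a symmetric system
\[ \mathbf A^\nu(\cdot,\mathsf w)\,\partial_\nu\mathsf w=\mathbf F(\cdot,\mathsf w)\,\mathsf w+O_*(\lambda^M). \]
The coefficients and their derivatives in $\mathsf w$ are $O_*(1)$. By \eqref{eq:straight}, $\mathbf A^\nu(\cdot,0)$ differs from the principal part of the background system by $O_*(\lambda)$.

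Let $\|\mathsf w\|_l=\sum_{|\gamma|\le l}\|(\lambda\partial_{x,y})^\gamma\mathsf w\|_{L^2}$ on a time slice of the lens. The Sobolev inequality gives
\[ \|(\lambda\partial_{x,y})^\gamma\mathsf w\|_{L^\infty}\le C\lambda^{-1}\|\mathsf w\|_l,\qquad |\gamma|\le l-2. \]
As long as $\|\mathsf w\|_l\le\lambda^2$, the principal coefficients are uniformly Lipschitz, and the boundary terms in the energy identity have the favorable sign. Consider the commutator with $(\lambda\partial_{x,y})^\gamma$. Each term has one factor $\lambda^{-1}$. It also has either a factor $O_*(\lambda)$ or at least two factors of $\mathsf w$. In the second case, all but one of these factors carry at most $l-2$ derivatives and are $O(\lambda)$ in $L^\infty$. Therefore
\[ \|\mathsf w(t)\|_l\le C\lambda^{M-1}+C\Bigl|\int_{t_n}^t\|\mathsf w(t')\|_l\,dt'\Bigr|. \]
Gronwall's inequality gives $\|\mathsf w\|_l\le C\lambda^{M-1}$. This improves the assumed bound, and the solution continues through the lens. Time derivatives are recovered from the equation, and we obtain $\|\mathsf w\|_{C^{l-2}}\le C\lambda^{M-l}$.
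\end{proof}

The difference $W-\bar W$ solves a homogeneous linear system with the principal part of the background, so it is supported in $\mathcal J$. In particular $Z=0$ for $2r_*<r<3r_*$. Extend $Z$ by zero to $r\le2r_*$. It vanishes on $\Sigma$ and hence everywhere, by Lemma~\ref{lem:constraints}. Restore the original background for $r<3r_*$. The metric $g$ and the closed form $\alpha$ of $W$ then satisfy \eqref{eq:level} at level $n$. The data were not changed near the beams $j>n$, so Lemma~\ref{lem:transport} gives \eqref{eq:optical}.

\subsection{Proof of Proposition \ref{prop:replace}}
By \eqref{eq:straight} and Lemma~\ref{lem:exact}, there is a profile $h$, determined by $W_{(0)}$ and $W_{(1)}$, such that
\[ \Phi_1^*g=\bar g+\lambda h(\cdot,U/\lambda)+O_*(\lambda^2),\qquad \Phi_1^*\alpha=d\bar\phi+\tilde a\cos(U/\lambda)\,dU+O_*(\lambda). \]
Near $K$, the Ricci tensor of $\Phi_1^*g$ is the square of $\Phi_1^*\alpha$. The full curvature is therefore bounded as $\lambda\to0$. For $P,P'\in\ker dU$, the coefficient of $\lambda^{-1}$ in its component $(\partial_U,P,\partial_U,P')$ is $-\frac12\partial_\vartheta^2h(P,P')$. This coefficient must vanish. Hence
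\[ h-\langle h\rangle=dU\otimes\theta+\theta\otimes dU \]
for a one-form profile $\theta$ of mean zero supported in $K$. Let $\Xi$ be the mean-zero vector profile with $\bar g(\partial_\vartheta\Xi,\cdot)=\theta$, and put
\[ \Phi_2=\id-\lambda^2\,\Xi(\cdot,U/\lambda),\qquad \Phi=\Phi_1\circ\Phi_2. \]
Then $\Phi^*g=\bar g+\lambda\langle h\rangle+O_*(\lambda^2)$, and $\Phi^*\alpha$ has the same expansion as $\Phi_1^*\alpha$.

Define $\Delta g=\Phi^*g-\bar g$. Let $\Delta\phi$ be the primitive of the closed form $\Phi^*\alpha-d\bar\phi$ on the convex set $\cD_n$ that vanishes at the origin. Both increments vanish for $r\le r_*$. Since $\Phi$ is the identity outside $K$, the new pair satisfies \eqref{eq:level} and \eqref{eq:optical}. Moreover,
\[ \|\Delta g\|_{C^1}+\|\Delta\phi-\lambda\tilde a\sin(U/\lambda)\|_{C^1}=O(\lambda). \]
Outside $K$ the profiles do not oscillate, so there the increments are $O(\lambda)$ in $C^n$. The functions $(U,Y)$ are uniformly bi-Lipschitz coordinates on the time slices of $K$, and $\int a_n^2\,dU\,dY=2m_n$. This proves (ii) for small $\lambda$.

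The cut-off backgrounds and the fields $X$ depend continuously on $\iota$ in $C^\infty$, and $\mathcal I$ is compact. Our estimates involve finitely many of their derivatives, so one value of $\lambda$ works for all $\iota$. For this fixed $\lambda$, the construction consists of finitely many algebraic operations, ordinary differential equations, and symmetric hyperbolic Cauchy problems. Each depends continuously on its coefficients and data. This proves (i).

Finally, $\mathcal J\cap\{t\le t_n\}$ lies in the open set $\{\tau_0<0\}$, which is disjoint from $Q$. For $t\le t_n$, the backgrounds $\ev$ and $\od$ and their gauges agree on this open set. By uniqueness at each step, the profiles $q$ and $W_{(i)}$, the data on the strip, the difference $W-\bar W$, and the maps $\Phi_1,\Phi_2$ are the same for both when $t\le t_n$. These maps move points by $O(\lambda)$ within $K$, and $t_{n+1}<t_n$. This proves (iii). \qed

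\section{The two limits and nonuniqueness}\label{sec:limit}

\subsection{Convergence and the common past}
We first fix the accuracy of the conversions. For $\iota\in\{\ev,\od\}$, the center line $\Gamma_n$ is a null geodesic of $g_0^\iota$ with affine parameter $V_n$. Its part with $0\le t\le1/2$ is compact and lies in $\{0<r\le Cv_n\}$. Geodesics of a smooth metric are stable under perturbations of the initial vector and $C^1$ perturbations of the metric. We can therefore choose a positive nondecreasing function
\[ \varepsilon(r)\le\delta\min\{r^2,1\},\qquad r>0, \]
with the following property. Suppose that $g$ is smooth off $\ell_\infty$ and
\begin{equation}\label{eq:accuracy}
|g-g_0^\iota|+|\partial(g-g_0^\iota)|\le\varepsilon(r).
\end{equation}
Adjust the time component of the initial vector of $\Gamma_n$ at $t=0$ so that it is null for $g$. Then the resulting geodesic $\widetilde\Gamma_n$ of $g$ stays within $m_{n+4}$ of $\Gamma_n$ in $C^1$, on the parameter interval where $\Gamma_n$ has $0\le t\le1/2$. Such a function exists because each $n$ restricts $\varepsilon(r)$ only for $r\le Cv_n$.

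Starting from $(g_0^\iota,0)$, apply Proposition~\ref{prop:replace} for $n=1,2,\ldots$, with tolerance $2^{-n}\varepsilon(r_*)$ at step $n$. The increments vanish for $r\le r_*$, so every partial sum satisfies \eqref{eq:accuracy}. In particular $|g-\eta|\le2\delta r^2$. By Proposition~\ref{prop:dust}(iii) and Proposition~\ref{prop:replace}(iii), the members $\ev$ and $\od$ agree on $\{t\le t_{n+1}\}\setminus Q$ after step $n$. The induction therefore continues. Let $(g^\iota,\phi^\iota)$ be the sum of $(g_0^\iota,0)$ and all increments, restricted to $\cD$.

The increment at step $n$ has $\cH$ norm at most $C(2^{-n}\delta+m_n^{1/2})$. Its $C^n$ norm outside $K_n$ is at most $2^{-n}$. Thus the series converges in $\cH$ and in $C^\infty_{\mathrm{loc}}(\cD\setminus\ell_\infty)$, uniformly in $\iota$. Its sum is continuous in $\iota$ in both topologies, and
\[ \|g^\iota-\eta\|_\cH+\|\phi^\iota\|_\cH\le C\delta+C\sum_{n\ge1}m_n^{1/2}\le\epsilon \]
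for small $\delta$ and $\mu$.

For $\iota=N$, the metric $g_0^N$ is smooth and only $N+1$ increments are nonzero. No dust remains after them, so $(g^N,\phi^N)$ is a smooth solution of \eqref{eq:ES} on $\cD$. Continuity in $\iota$ gives the convergence in Theorem~\ref{thm:main}(i). The Ricci tensor is a sum of derivatives and products of Christoffel symbols, and the wave equation has divergence form. Both equations therefore pass to limits in $\cH$. This proves (i). All increments for $\ev$ and $\od$ agree for $t\le0$, and so do the dust metrics. This proves (ii).

\subsection{The limits are not isometric}
Suppose that $\Psi$ is a map as in Theorem~\ref{thm:main}(iii), defined on a connected neighborhood. At $t=0$, its differential fixes the tangent plane of the slice and sends the future unit normal to itself. Hence $d\Psi=\id$ there, and $\Psi$ preserves time orientation.

The map $\Psi$ is smooth near every interior point $P$ such that neither $P$ nor $\Psi(P)$ lies on $\ell_\infty$. Indeed, it preserves the length of timelike curves. It therefore maps short timelike geodesics, which are the local maximizers of length, to timelike geodesics. Thus $\Psi\circ\exp_{P'}=\exp_{\Psi(P')}\circ\,d\Psi$ on short timelike vectors, and we take $P'$ slightly in the past of $P$.

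Let $n$ be large and even. The parts of the geodesics $\widetilde\Gamma_n$ and $\widetilde\Gamma_{n+1}$ of $g^\ev$ with $0\le t\le v_n$ lie in the domain of $\Psi$. The corresponding geodesics of $g^\od$ have the same initial points and vectors, and all four avoid $\ell_\infty$. Hence $\Psi$ maps the first two to the second two and preserves their affine parameters.

Put $d=m_{n+2}^{3/2}$, so that $m_{n+3}\le dm_n$. We return to the notation $O(\cdot)$ of Section~\ref{sec:dust}. By Proposition~\ref{prop:dust}(iv), the two geodesics of $g^\ev$ contain points
\[ P^\pm=E_n\pm dL_n+O(dm_n),\qquad \widetilde P^\pm=E_n\pm dL_{n+1}+O(dm_n), \]
respectively. The straight segments from $P^-$ to $\widetilde P^+$ and from $\widetilde P^-$ to $P^+$ have direction $L_n+L_{n+1}+O(m_n)$. We have
\[ \eta(L_n+L_{n+1},L_n+L_{n+1})=-v_n^2/4, \]
while $|g^\ev-\eta|\le\delta v_n^4$ on these segments. Both are therefore future timelike, and their images under $\Psi$ are future timelike for $g^\od$.

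The affine parameters of $P^\pm$ differ by at most $Cd$, and so do those of $\widetilde P^\pm$. It follows that
\[ t(\Psi P^-)\le t(\Psi\widetilde P^+)\le t(\Psi\widetilde P^-)+Cd\le t(\Psi P^+)+Cd\le t(\Psi P^-)+2Cd. \]
Causal curves have bounded coordinate speed, so $|\Psi\widetilde P^+-\Psi P^-|\le Cm_{n+2}^{3/2}$. However, these two points lie within $m_{n+4}$ of the center lines $\Gamma_{n+1}$ and $\Gamma_n$ of $g_0^\od$. Proposition~\ref{prop:dust}(iv) then gives
\[ m_{n+2}\le C^{n+1}m_{n+2}^{3/2}, \]
which is false for large $n$. This proves (iii).

It remains to treat the metrics \eqref{eq:lift}. The space $\cH$ is a Banach algebra, so (i) and (ii) carry over. The curves $\widetilde\Gamma_n\times\{0\}$ are null geodesics of $\widehat g$ after a change of affine parameter with derivative $e^{-\sqrt2\phi}$, which is close to one. The two segments above, placed at $z=0$, are timelike for $\widehat g^\ev$. Timelike curves of $\widehat g^\od$ project to timelike curves of $g^\od$. The argument for (iii) therefore applies without further change, and the proof of Theorem~\ref{thm:main} is complete. \qed

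\begin{thebibliography}{99}\small
\bibitem{AGS} L. Andersson, N. Gudapati and J. Szeftel, Global regularity for the $2+1$ dimensional equivariant Einstein-wave map system, arXiv:1501.00616.
\bibitem{BN} A. Bressan and T. Nguyen, Non-existence and non-uniqueness for multidimensional sticky particle systems, arXiv:1312.1636.
\bibitem{Burnett} G. A. Burnett, The high-frequency limit in general relativity, \emph{J. Math. Phys.} 30 (1989).
\bibitem{Choi} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.
\bibitem{CB} Y. Choquet-Bruhat, Construction de solutions radiatives approch\'ees des \'equations d'Einstein, \emph{Comm. Math. Phys.} 12 (1969).
\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, \emph{Comm. Math. Phys.} 14 (1969).
\bibitem{Chr} D. Christodoulou, \emph{The Formation of Black Holes in General Relativity}, EMS, 2009.
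\bibitem{Coiculescu} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.
\bibitem{DJH} S. Deser, R. Jackiw and G. 't Hooft, Three-dimensional Einstein gravity: dynamics of flat space, \emph{Ann. Physics} 152 (1984).
\bibitem{DS} S. Deser and A. R. Steif, Gravity theories with lightlike sources in $D=3$, arXiv:hep-th/9208018.
\bibitem{EL} B. Ettinger and H. Lindblad, A sharp counterexample to local existence of low regularity solutions to Einstein's equations in wave coordinates, arXiv:1603.05167.
\bibitem{Friedrich} H. Friedrich, Hyperbolic reductions for Einstein's equations, \emph{Classical Quantum Gravity} 13 (1996).
\bibitem{GT} R. Geroch and J. Traschen, Strings and other distributional sources in general relativity, \emph{Phys. Rev. D} 36 (1987).
\bibitem{Gues} O. Gu\`es, D\'eveloppement asymptotique de solutions exactes de syst\`emes hyperboliques quasilin\'eaires, \emph{Asymptotic Anal.} 6 (1993).
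\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.
\bibitem{HL} C. Huneau and J. Luk, High-frequency backreaction for the Einstein equations under polarized $\mathbb U(1)$ symmetry, arXiv:1706.09501.
\bibitem{JR} J.-L. Joly and J. Rauch, Justification of multidimensional single phase semilinear geometric optics, \emph{Trans. Amer. Math. Soc.} 330 (1992).
\bibitem{KR} S. Klainerman and I. Rodnianski, Rough solutions of the Einstein-vacuum equations, \emph{Ann. of Math.} 161 (2005).
\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, The bounded $L^2$ curvature conjecture, \emph{Invent. Math.} 202 (2015).
\bibitem{LL} B. Le Floch and P. G. LeFloch, Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection, arXiv:2605.31585.
\bibitem{LS} P. G. LeFloch and J. Smulevici, Weakly regular $T^2$-symmetric spacetimes. The global geometry of future Cauchy developments, \emph{J. Eur. Math. Soc.} 17 (2015).
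\bibitem{LR1} J. Luk and I. Rodnianski, Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations, \emph{Camb. J. Math.} 5 (2017).
\bibitem{LR2} J. Luk and I. Rodnianski, High-frequency limits and null dust shell solutions in general relativity, arXiv:2009.08968.
\bibitem{LVdM} J. Luk and M. Van de Moortel, Nonlinear interaction of three impulsive gravitational waves I, II, arXiv:2101.08353 and arXiv:2106.05479.
\bibitem{Majda} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.
\bibitem{Moncrief} V. Moncrief, Reduction of Einstein's equations for vacuum space-times with spacelike $U(1)$ isometry groups, \emph{Ann. Physics} 167 (1986).
\bibitem{Norris} J. R. Norris, Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent, \emph{Ann. Appl. Probab.} 9 (1999).
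\bibitem{ST} H. F. Smith and D. Tataru, Sharp local well-posedness results for the nonlinear wave equation, \emph{Ann. of Math.} 162 (2005).
\bibitem{Tataru} D. Tataru, Rough solutions for the wave maps equation, \emph{Amer. J. Math.} 127 (2005).
\bibitem{Touati1} A. Touati, Einstein vacuum equations with $\mathbb U(1)$ symmetry in an elliptic gauge: local well-posedness and blow-up criterium, arXiv:2101.09093.
\bibitem{Touati2} A. Touati, The reverse Burnett conjecture for null dusts, arXiv:2402.17530.
\end{thebibliography}
\end{document}
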